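\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,a4wide}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}

\newcommand{\g}{\mathfrak g}
\newcommand{\kk}{\mathfrak k}
\newcommand{\h}{\mathfrak h}
\newcommand{\p}{\mathfrak p}
\newcommand{\aaa}{\mathfrak a}
\newcommand{\m}{\mathfrak m}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\id}{\operatorname{id}}

\title{\bf ON q-ANALOGUES OF HARISH-CHANDRA MODULES AND UNITARY
REPRESENTATIONS FOR BOUNDED SYMMETRIC DOMAINS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Fix an irreducible bounded symmetric domain $G/K$. We take for $G$ the
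connected real form of a simply connected complex simple group, and write
$\g$, $\kk$ for the complexified Lie algebras. There is a grading
$\g=\g_{-1}\oplus\kk\oplus\g_1$, so $\kk$ is a Levi subalgebra and the
Drinfeld--Jimbo algebra $U_q\g$ contains $U_q\kk$. From this pair
S.~Sinel'shchikov and L.~Vaksman \cite{SV} built q-analogues of the domain, of
the holomorphic bundles over it and of their Dolbeault complexes.

Classically such objects serve to produce representations of $G$. Two
questions therefore underlie the quantum theory (see \cite{Va}). Which unitary
representations of $G$ have q-analogues? What are the simple Harish-Chandra
modules over $U_q\g$, and which of them are unitarizable?

Answers are known for the disc \cite{BK} and for the ball \cite{GIK}, where
explicit bases are available. In higher rank, to our knowledge, only individual
series have been treated. Among them are highest weight modules \cite{Ja},
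degenerate principal series \cite{Be} and spherical principal series
\cite{BSV}. A first step towards cohomological induction was made in
\cite{SSV}.

We answer the first question in full, and the second one outside a thin set of
central characters. For all domains, the exceptional ones included, and all
$q\in(0,1)$, we prove the following.

\begin{itemize}
\item Every admissible $(\g,K)$-module has a functorial q-analogue with the
same $K$-types. Unitary modules stay unitary.
\item This functor is an equivalence of categories at each non-resonant
infinitesimal character, in particular at each real one. At these characters
the classical and quantum unitary duals coincide.
\item With no restriction on the central character, every simple quantum module
is admissible and is a subquotient of a quantum principal series.
\end{itemize}

The precise statements are in Section 2. The disc already shows that some
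restriction is needed in the second of them (Section 8). For complex quantum
groups a comparison of unitary duals was made by Y.~Arano \cite{A} by other
means.

Our main tool comes from the work of V.~Toledano Laredo and X.~Xu
\cite{TL,TX,X}, preceded in the Poisson setting by that of P.~Boalch \cite{Bo}.
They obtain Drinfeld twists and R-matrices from a differential equation with an
irregular singular point. Sections 4 and 5 follow this idea and reprove the
Drinfeld--Kazhdan--Lusztig theorem \cite{Dr2,KL} in the form we need. We claim
no novelty for these two sections. The new observation is that for a Hermitian
pair the equation splits into finite dimensional ones on every admissible
module. The way back from quantum to classical modules rests on a count of
dimensions (Section 11). Its last part is modelled on the algebraic proof of
Harish-Chandra's subquotient theorem \cite{Le}.

\bigskip
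\section{Classical and quantum Harish-Chandra modules}

Let $\h\subset\kk$ be a Cartan subalgebra. Number the simple roots
$\alpha_1,\ldots,\alpha_l$ so that $\alpha_1,\ldots,\alpha_{l-1}$ are those of
$\kk$. We write $W$ for the Weyl group, $P$ for the weight lattice, $\rho$ for
the half sum of positive roots, and $\varpi_i$, $\varpi_i^\vee$ for the
fundamental weights and coweights. An element of $\h^*$ is called real if it
lies in the real span of $P$.

Put $q=e^{-h/2}$ with $h>0$, and $q_i=q^{(\alpha_i,\alpha_i)/2}$. The algebra
$U=U_q\g$ has generators $E_i$, $F_i$ and $K_\mu$, $\mu\in P$. We set
$K_i=K_{\alpha_i}$ and keep the conventions of \cite{SV}:
$$[E_i,F_j]=\delta_{ij}\frac{K_i-K_i^{-1}}{q_i-q_i^{-1}},\qquad
\Delta E_i=E_i\otimes1+K_i\otimes E_i,\qquad
\Delta F_i=F_i\otimes K_i^{-1}+1\otimes F_i,$$
$$K_\mu^*=K_\mu,\qquad E_i^*=K_iF_i\quad(i<l),\qquad E_l^*=-K_lF_l.$$
The subalgebra $U_q\kk$ is generated by the $K_\mu$ and by $E_i,F_i$ with
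$i<l$. On $U\g$ the involution $*$ is given by $x^*=-x$ on the real Lie algebra
of $G$. In both settings a sesquilinear pairing of two modules is {\sl
invariant} if $\langle xu,u'\rangle=\langle u,x^*u'\rangle$. A module is {\sl
unitarizable} if it has a positive definite invariant form.

By a {\sl quantum module} we mean a $U$-module which is graded by $P$, with
$K_\mu$ acting in weight $\nu$ as $q^{(\mu,\nu)}$, and which is a sum of finite
dimensional $U_q\kk$-modules. The simple $U_q\kk$-modules that can occur have
the same highest weights and characters as the irreducible representations of
$K$. We call both of them $K$-types, and write $\Hom_K$ in both settings. A
module is {\sl admissible} if each $K$-type has finite multiplicity in it.

Regard $e^\mu\in\C[P]$ as the function $y\mapsto q^{2(\mu,y)}$ on $\h^*$, and
set $\cZ=\C[P]^W$. There is an isomorphism $f\mapsto Z_f$ of $\cZ$ onto the
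center of $U$ such that $Z_f$ acts as $f(\lambda)$ on a module of highest
weight $\lambda-\rho$ \cite{JL}. Every maximal ideal of $\cZ$ has the form
$\m_\lambda=\{f\,|\,f(\lambda)=0\}$ with $\lambda\in\h^*$.

Let $HC_\lambda$ be the category of finitely generated $(\g,K)$-modules with
generalized infinitesimal character $\lambda$. By Harish-Chandra's theorems its
objects are admissible and of finite length, and only finitely many of them are
simple \cite{KV}. Let $HC_{q,\lambda}$ be the category of finitely generated
quantum modules killed by a power of $\m_\lambda$.

\medskip
\underline{Definition.} The weight $\lambda\in\h^*$ is {\sl non-resonant} if
$$h\cdot{\rm Im}\,(\lambda,\mu)\notin2\pi\Z\setminus\{0\}\qquad
\hbox{for all }\mu\in P.\eqno(2.1)$$

A real $\lambda$ is non-resonant for every $q$. For fixed $q$ the resonant
weights lie in countably many real hyperplanes, and a fixed $\lambda$ is
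resonant for at most countably many $q$.

\begin{theorem}\label{T1}
For every $q\in(0,1)$ there is an exact functor $Q$ from admissible
$(\g,K)$-modules to admissible quantum modules. It is the identity on the
underlying vector spaces and linear maps, and has the following properties.

i) $M$ and $Q(M)$ have the same $K$-submodules, with the same $K$-types.

ii) If $M$ has infinitesimal character $\lambda$, then $Z_f$ acts on $Q(M)$ as
$f(\lambda)$.

iii) An invariant pairing of $M$ and $M'$ is an invariant pairing of $Q(M)$ and
$Q(M')$. In particular, $Q(M)$ is unitarizable whenever $M$ is.

iv) The operators $E_i,F_i$ on $Q(M)$ are real analytic in $h$, and tend to
Chevalley generators of $\g$ as $q\to1$.
\end{theorem}

\begin{theorem}\label{T2}
Let $\lambda$ be non-resonant. Then $Q:HC_\lambda\to HC_{q,\lambda}$ is an
equivalence of categories. A Hermitian form on $M\in HC_\lambda$ is invariant
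for $M$ if and only if it is invariant for $Q(M)$. Hence $Q$ gives a bijection
between the classes of simple unitarizable modules in the two categories.
\end{theorem}

Let $I(\delta,\nu)$ denote the $(\g,K)$-modules of the principal series,
induced from a minimal parabolic subgroup of $G$.

\begin{theorem}\label{T3}
A finitely generated quantum module killed by a power of a maximal ideal of
$\cZ$ is admissible. Every simple quantum module is admissible and is a
subquotient of some $Q(I(\delta,\nu))$.
\end{theorem}

\bigskip
\section{Quantization: the outline}

At the first step we solve a differential equation on tensor products of finite
dimensional modules and obtain a twist. At the second step we read off $E_i$
and $F_i$ from the Stokes matrices of this equation. At the third step we use
the same formulae on admissible modules. The relations survive because of the
following notion.

\medskip
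\underline{Definition.} Fix a finite dimensional $\g$-module $V$. A {\sl
regular family} assigns to each admissible $M$ and each $h\in\mathbb R$ an
operator $X_M(h)$ on $M\otimes V$ in such a way that

i) for each vector $u$, the map $h\mapsto X_M(h)u$ takes values in a finite
dimensional subspace and is real analytic on $\mathbb R$;

ii) its Taylor series at $h=0$ is given by an element of
$(U\g\otimes\End V)[[h]]$ independent of $M$ and $u$.

\medskip
Sums, products and matrix elements with respect to $V$ of regular families are
regular.

\begin{lemma}\label{transfer}
A regular family which vanishes for all finite dimensional $M$ vanishes for all
admissible $M$.
\end{lemma}

{\bf Proof.} Finite dimensional modules separate the elements of $U\g$. So the
series in ii) is zero, and i) finishes the proof.

\bigskip
\section{Quantization: step one}

In this section and the next, $h$ is any real number and $\kappa=h/(2\pi i)$.
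All modules are finite dimensional, have weights in $P$, and carry scalar
products invariant under the compact real form. The corresponding adjoint is
denoted by $\dagger$.

For $0\le s\le l$ let $\g^{(s)}\supset\h$ be the Levi subalgebra with simple
roots $\alpha_1,\ldots,\alpha_s$. Thus $\g^{(0)}=\h$, $\g^{(l-1)}=\kk$ and
$\g^{(l)}=\g$. Let $\Omega^{(s)}$ be the Casimir tensor of $\g^{(s)}$ for the
restriction of $(\cdot,\cdot)$, and let $\Phi^{(s)}$ be the
Knizhnik--Zamolodchikov associator of $\kappa\Omega^{(s)}$. By Drinfeld's
theorem \cite{Dr2,NT}, this associator and the flip composed with
$e^{\pi i\kappa\Omega^{(s)}}=q^{-\Omega^{(s)}}$ make the $\g^{(s)}$-modules a
braided tensor category.

Fix $s\ge1$. Omit the index $s$, mark the objects of index $s-1$ with a prime,
and put $D=\varpi_s^\vee$. On a product $V_1\otimes V_2$ of $\g^{(s)}$-modules
consider the equation
$$\frac{dF}{dz}=\Bigl(iD_1+\frac{\kappa\Omega}{z}\Bigr)F,\qquad
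D_1=D\otimes1.\eqno(4.1)$$
The component of $\Omega$ commuting with $D_1$ is $\Omega'$. So Lemma
\ref{stokes} of the appendix provides solutions $F_\pm$ normalized at
$\pm\infty$, and Stokes matrices $C_\pm$. As $\kappa\Omega$ is skew-Hermitian,
there is also a solution $F_0(z)=(1+O(z))z^{\kappa\Omega}$. Set
$$j=F_+^{-1}F_0=\lim_{x\to+\infty}j(x),\qquad
j(x)=x^{-\kappa\Omega'}e^{-ixD_1}F_0(x).$$
The operators $j(x)$ and $j$ are unitary, natural in $V_1,V_2$, and commute
with $\g^{(s-1)}$.

The substitution $F(z)\mapsto F_{21}(-z)e^{iz(D_1+D_2)}$ takes solutions on
$V_2\otimes V_1$ to solutions on $V_1\otimes V_2$. It takes $F_\pm$ to $F_\mp$.
In the upper half-plane it takes $F_0$ to $F_0e^{-\pi i\kappa\Omega}$.
Therefore
$$C_+=j_{21}\,q^{-\Omega}j^{-1},\qquad C_-=(C_+)_{21}.\eqno(4.2)$$

\begin{proposition}\label{twist}
On $V_1\otimes V_2\otimes V_3$ one has
$j_{23}\,j_{1,23}\,\Phi=\Phi'\,j_{12}\,j_{12,3}$.
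\end{proposition}

{\bf Proof.} For $x,y>0$ consider the compatible system
$$\partial_x\Psi=\Bigl(iD_1+\frac{\kappa\Omega_{12}}x+
\frac{\kappa\Omega_{13}}{x+y}\Bigr)\Psi,\qquad
\partial_y\Psi=\Bigl(-iD_3+\frac{\kappa\Omega_{23}}y+
\frac{\kappa\Omega_{13}}{x+y}\Bigr)\Psi.\eqno(4.3)$$
Let $T(x,y)=(1+O(y))y^{\kappa\Omega_{23}}$ solve the second equation. Then
$\Psi_R=T(x,y)(F_0)_{1,23}(x)$ is a unitary solution of both. Exchanging the
roles of $x$ and $y$ gives a unitary solution $\Psi_L$, which behaves as
$x^{\kappa\Omega_{12}}y^{\kappa(\Omega_{13}+\Omega_{23})}$ for $x\ll y\ll1$.

The constant $\Phi_D=\Psi_R^{-1}\Psi_L$ is $\Phi$ for $D=0$, by the definition
of the associator. Rescaling $(x,y)$ shows that $\Phi_{tD}$ is conjugate to
$\Phi_D$ by $t^{\kappa(\Omega_{12}+\Omega_{13}+\Omega_{23})}$. This operator is
unitary and commutes with $\Phi$. Letting $t\to0$ we get $\Phi_D=\Phi$.

Define $T'$, $\Psi_R'$, $\Psi_L'$ in the same way, with $\Omega'$ in place of
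$\Omega$ and the same $D$. Put $\Gamma_R=(\Psi_R')^{-1}\Psi_R$ and
$\Gamma_L=(\Psi_L')^{-1}\Psi_L$, so that $\Gamma_R\Phi=\Phi'\Gamma_L$. Apply
Lemma \ref{scatter} to each equation of (4.3). For large $x$, respectively $y$,
it gives
$$\|\Gamma_R(\tilde x,y)-\Gamma_R(x,y)\|\le c/x\quad(\tilde x\ge x),\qquad
\|\Gamma_R(x,\tilde y)-\Gamma_R(x,y)\|\le c/y\quad(\tilde y\ge y),$$
uniformly in the other variable. So $\Gamma_R$ and $\Gamma_L$ have limits as
$x,y\to\infty$, and these can be computed in either order.

Now $\Gamma_R=u^{-1}(T')^{-1}Tu\cdot j_{1,23}(x)$ with the unitary
$u=e^{ixD_1}x^{\kappa(\Omega'_{12}+\Omega'_{13})}$. For fixed $y$ and
$x\to\infty$ the last term of the second equation disappears, so $(T')^{-1}T$
tends to $j_{23}(y)$. This operator commutes with $u$. Hence
$\Gamma_R(\infty,y)=j_{23}(y)j_{1,23}$, and the limit of $\Gamma_R$ is
$j_{23}j_{1,23}$. The other order of limits shows likewise that $\Gamma_L$
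tends to $j_{12}j_{12,3}$.

\bigskip
\section{Quantization: step two}

Put $J=j^{(1)}j^{(2)}\cdots j^{(l)}$. Since $\Phi^{(0)}=1$, Proposition
\ref{twist} and naturality give $J_{23}J_{1,23}\Phi^{(l)}=J_{12}J_{12,3}$. From
now on $\Omega=\Omega^{(l)}$. On the algebra of natural operators on finite
dimensional $\g$-modules, with its usual coproduct $\Delta_0$, set
$$\Delta_h=J\Delta_0(\cdot)J^{-1},\qquad R=J_{21}\,q^{-\Omega}J^{-1}.$$
Then $\Delta_h$ commutes with $\dagger$, and twisting Drinfeld's hexagon
identity gives
$$R\,\Delta_h(\cdot)=\Delta_h^{op}(\cdot)R,\qquad
(\Delta_h\otimes\id)R=R_{13}R_{23},\qquad R^\dagger=R_{21}.\eqno(5.1)$$
Let $K_\mu$ act in weight $\nu$ as $q^{(\mu,\nu)}$. These operators are
group-like for $\Delta_h$.

Write $\beta\succ0$ if the last non-zero coordinate of $\beta$ in the basis
$\alpha_1,\ldots,\alpha_l$ is positive. By (4.2), Lemma \ref{stokes} ii) and
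induction on $s$,
$$R=q^{-\Omega^{(0)}}+\hbox{terms of weight $(\beta,-\beta)$ with
$\beta\succ0$}.\eqno(5.2)$$

Fix $i$. Take an orthonormal weight basis of the simple module $V$ of highest
weight $\varpi_i$. Let $v$ and $v'$ be its vectors of weights $\varpi_i$ and
$\varpi_i-\alpha_i$, and let $\ell_{ab}$ be the matrix elements of $R$ in the
second factor $V$. Define
$$e_i=\ell_{v'v}K_{\varpi_i},\qquad f_i=K_i^{-1}e_i^\dagger,\qquad
E_i=\frac{e_i}{q_i^{1/2}(q_i^{-1}-q_i)},\qquad
F_i=\frac{f_i}{q_i^{1/2}(q_i^{-1}-q_i)}.\eqno(5.3)$$

\begin{proposition}\label{findim}
For $h\ne0$ the operators $E_i,F_i,K_\mu$ satisfy the relations of $U$.
Moreover, $\Delta_h$ is the coproduct of $U$, and $R$ is its universal
R-matrix.
\end{proposition}

{\bf Proof.} By (5.1), $\Delta_h\ell_{v'v}=\sum_a\ell_{v'a}\otimes\ell_{av}$.
The other weights of $V$ lie below $\varpi_i-\alpha_i$, so by (5.2) only
$a=v,v'$ contribute. Also $\ell_{vv}=K_{-\varpi_i}$ and
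$\ell_{v'v'}=K_{\alpha_i-\varpi_i}$. Hence
$$\Delta_he_i=e_i\otimes1+K_i\otimes e_i,\qquad
\Delta_hf_i=f_i\otimes K_i^{-1}+1\otimes f_i.$$

Write $f_iv=cv'$. The $(v',v)$ matrix element of
$R\Delta_h(f_j)=\Delta_h^{op}(f_j)R$ reads
$$[e_i,f_j]=\delta_{ij}\,c\,(K_i^{-1}-K_i).$$
Evaluating on $v$ we find $q_i^{-1}|c|^2=c(q_i^{-1}-q_i)$, so $c=0$ or
$c=1-q_i^2$. If $c=0$, then by (5.2) $R$ is a scalar on the span of
$v\otimes v'$ and $v'\otimes v$. This is impossible, because
$R^\dagger R=Jq^{-2\Omega}J^{-1}$ has two distinct eigenvalues on this weight
space. So $c=1-q_i^2$, and $[E_i,F_j]$ has the required value.

The Serre relations follow in the usual way. The operator
$({\rm ad}\,E_i)^{1-a_{ij}}E_j$ is killed by ${\rm ad}\,F_i$ and has positive
weight for $\alpha_i^\vee$. It lies in a finite dimensional
$U_{q_i}\mathfrak{sl}_2$-module, so it is zero. Taking adjoints gives the
relations for the $F_i$.

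A simple $\g$-module keeps its character, so it is simple over $U$. A product
of two simple modules is generated by the product of a highest and a lowest
vector. On this vector both $R$ and the universal R-matrix act as
$q^{-\Omega^{(0)}}$. Both intertwine $\Delta$ with $\Delta^{op}$, so they are
equal.

\bigskip
\section{Quantization: step three}

Let $M$ be admissible and $V$ a finite dimensional $\g$-module. The operator
$J'=j^{(1)}\cdots j^{(l-1)}$ involves only the action of $\kk$, so it is
defined on $M\otimes V$.

Consider (4.1) on $M\otimes V$ with $s=l$. The element $D=\varpi_l^\vee$ is
central in $\kk$. Hence $D_1$ and $\Omega$ both preserve the isotypic
components of $M\otimes V$ under the diagonal action of $K$. These components
are finite dimensional. For a $K\times K$-invariant scalar product, $D_1$ and
$\Omega^{(l-1)}$ are self-adjoint on them. So Lemma \ref{stokes} defines
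$C_\pm$ on $M\otimes V$, with no condition on the spectrum of $\Omega$. Set
$$R=J'_{21}\,C_+\,(J')^{-1},\qquad
R_{21}=J'\,C_-\,(J'_{21})^{-1}.\eqno(6.1)$$
By (4.2) this agrees with Section 5 when $M$ is finite dimensional.

\begin{lemma}\label{regular}
The families $R$ and $R_{21}$ are regular.
\end{lemma}

{\bf Proof.} Fix $s$ and use the notation of Section 4. Let $\Omega_n$ be the
component of degree $n$ for ${\rm ad}\,D_1$. Let $\Pi(b,a)$ be the propagator
from $a$ to $b$, through the closed upper half-plane, of the equation with
coefficient $\kappa z^{-1}\sum_ne^{-inz}\Omega_n$. Then
$$C_+=\lim_{x\to\infty}x^{-\kappa\Omega'}\Pi(-x,x)\,x^{\kappa\Omega'},\qquad
j=\lim_{x\to\infty,\ \varepsilon\to0}
x^{-\kappa\Omega'}\Pi(x,\varepsilon)\,\varepsilon^{\kappa\Omega}.$$
We use the first formula for $s=l$ and the second for $s<l$. On each finite
dimensional component the convergence is locally uniform for complex $h$ near
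the real axis, by Lemma \ref{stokes} iii). So the limits are real analytic in
$h$, and their Taylor coefficients are the limits of the Taylor coefficients.

By Picard iteration, the coefficient of $h^k$ under the limit sign is a
polynomial of degree $k$ in the $\Omega_n$, independent of the modules. Such
polynomials span a finite dimensional subspace of $U\g\otimes U\g$, which acts
faithfully on some product of finite dimensional modules. So the coefficients
converge in this subspace. The same argument applies to $C_-$, to the flipped
operators and to the inverses.

\medskip
{\bf Proof of Theorem \ref{T1}.} Define $E_i,F_i$ on $M$ by (5.3), reading
$\ell_{v'v}^\dagger$ as the $(v,v')$ matrix element of $R_{21}$. The numerators
vanish at $h=0$, so $E_i$ and $F_i$ are regular families. By Proposition
\ref{findim} and Lemma \ref{transfer} they satisfy the relations of $U$. This
defines $Q(M)$. Morphisms of $(\g,K)$-modules commute with (6.1), so $Q$ is an
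exact functor.

For $i<l$ only the component $q^{-\Omega^{(l-1)}}$ of $C_\pm$ contributes to
$E_i$ and $F_i$. These operators thus depend only on the $\kk$-module $M$, and
naturally so. Each simple $\kk$-module becomes a $U_q\kk$-module with the same
character. This proves i).

The family $Z_f$ is regular. Its values on simple finite dimensional modules
show that its Taylor coefficients are central in $U\g$, and that their values
at an infinitesimal character $\lambda$ are the Taylor coefficients in $h$ of
$f(\lambda)$. Now ii) follows by analyticity.

The identity $E_i^\dagger=K_iF_i$ holds on finite dimensional modules, hence
for the Taylor series. On elements of $U\g$ of weight $\pm\alpha_i$ the
involution $*$ equals $\dagger$ for $i<l$ and $-\dagger$ for $i=l$. So for an
invariant pairing and a generator $x$ of $U$, the analytic function
$\langle xu,u'\rangle-\langle u,x^*u'\rangle$ of $h$ has zero Taylor series.
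This proves iii).

Finally, $J=1$ at $h=0$. So the constant terms of $E_i,F_i$ are primitive
elements of weights $\pm\alpha_i$ with commutator $\alpha_i^\vee$, which gives
iv).

\bigskip
\section{Submodules and morphisms}

\begin{proposition}\label{sub}
Let $\lambda$ be non-resonant, and let $M$ be a direct sum of a module in
$HC_\lambda$ and a module in $HC_{\overline\lambda}$. Then $M$ and $Q(M)$ have
the same submodules.
\end{proposition}

{\bf Proof.} Submodules of $M$ are submodules of $Q(M)$ by functoriality. Let
$N$ be a submodule of $Q(M)$. It is stable under $\kk$ by Theorem \ref{T1} i).
Take $V=\g$.

On $Q(M)\otimes Q(V)$ the universal R-matrix is $q^{-\Omega^{(0)}}$ times a
polynomial in the generators. The coefficients of this polynomial are rational
in the $q_i$ and have no poles for $h>0$ \cite{CP}. Clear the denominators and
apply Proposition \ref{findim} and Lemma \ref{transfer}. We find that the
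operators (6.1) are the universal R-matrix and its flip. So they preserve
$N\otimes V$, and therefore so do $C_+$ and $C_-$.

By Kostant's theorem \cite{Ko}, tensoring with $V$ changes an infinitesimal
character by weights of $V$. So each eigenvalue of $\Omega$ on $M\otimes V$
differs by a real number from $(\lambda,\mu)$ or $(\overline\lambda,\mu)$, with
$\mu\in P$. The real parts of the eigenvalues of $\kappa\Omega$ thus lie in the
group $\{h\,{\rm Im}(\lambda,\mu)/2\pi\,|\,\mu\in P\}$. By (2.1) this group
contains no non-zero integer.

Apply Lemma \ref{liouville} to each isotypic component of $M\otimes V$. It
shows that $\Omega$ preserves $N\otimes V$. Since $\g$ acts faithfully on $V$,
the space $N$ is stable under $\g$.

\medskip
In particular, $Q$ maps $HC_\lambda$ to $HC_{q,\lambda}$ and takes simple
modules to simple ones. Applied to graphs of linear maps, the proposition shows
that $Q$ is fully faithful on $HC_\lambda$.

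Let $M^h\in HC_{\overline\lambda}$ be the Hermitian dual of $M\in HC_\lambda$.
By Theorem \ref{T1} iii), $Q(M^h)$ is the Hermitian dual of $Q(M)$. An
invariant form on $Q(M)$ is thus a morphism $Q(M)\to Q(M^h)$. Its graph is
stable under $\g$, so the form is invariant for $M$.

All that remains of Theorem \ref{T2} is to show that every object of
$HC_{q,\lambda}$ comes from $HC_\lambda$.

\bigskip
\section{The simplest example}

Take $G=SU(1,1)$ with $(\alpha,\alpha)=2$, and identify $\lambda$ with the
number $(\lambda,\alpha)$. A principal series module $I$ with infinitesimal
character $\lambda$ has a basis of weight vectors $u_n$, where $n$ runs over
the integers of one parity. Put $a=(\lambda-n-1)/2$ and $b=(\lambda+n+1)/2$.
Classically, raising and then lowering multiplies $u_n$ by $ab$. In $Q(I)$,
Theorem \ref{T1} ii) gives
$$FE\,u_n=\frac{(q^a-q^{-a})(q^b-q^{-b})}{(q-q^{-1})^2}\,u_n
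=\frac{q^\lambda+q^{-\lambda}-q^{n+1}-q^{-n-1}}{(q-q^{-1})^2}\,u_n.\eqno(8.1)$$
For real $\lambda$ this factor has the same sign and the same zeros as $ab$, in
accordance with Theorem \ref{T2}.

At resonant $\lambda$ two things can go wrong. If $\lambda=n+1+4\pi i/h$, then
$I$ is simple while $Q(I)$ is not. If ${\rm Im}\,\lambda=2\pi/h$, then (8.1) is
negative for all $n$, so $Q(I)$ is unitarizable while $I$ is not. The latter
modules form the strange series of \cite{BK}.

\bigskip
\section{Universal modules}

Let $r$ be the rank of the domain and $\p=\g_{-1}\oplus\g_1$. Let $\aaa$ be a
Cartan subspace for $G/K$, and $L$ its centralizer in $K$. Fix a non-zero
finite dimensional $K$-module $\tau$ and put $d=\dim\End_L\tau$.

Let $U_+$ and $U_-$ be the subalgebras generated by the finite dimensional
spaces $\p_+={\rm ad}(U_q\kk)E_l$ and $\p_-={\rm ad}(U_q\kk)(F_lK_l)$. They
have the graded characters of the symmetric algebras $S(\g_{\pm1})$, and
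multiplication $U_-\otimes U_+\otimes U_q\kk\to U$ is bijective \cite{Va,Z}.
Filter $U$ by giving degree one to $E_l,F_l$ and degree zero to $U_q\kk$. Then
$$U(\tau)=U\otimes_{U_q\kk}\tau\simeq U_-\otimes U_+\otimes\tau$$
is a filtered quantum module with the graded character of $S(\p)\otimes\tau$.

For a quantum module $N$ put $N^\tau=\Hom_K(\tau,N)=\Hom_U(U(\tau),N)$. This
space is a left module over the $\cZ$-algebra
$$\cH=U(\tau)^\tau=\End_U(U(\tau))^{op}.$$
As $U(\tau)$ is projective, the functor $N\mapsto N^\tau$ is exact, and each
subquotient of $N^\tau$ comes from a subquotient of $N$. If $N$ is simple and
$N^\tau\ne0$, then $N^\tau$ is simple and determines $N$.

By the theorem of Kostant and Rallis \cite{KR}, $S(\p)$ is the tensor product
of $S(\p)^K$ and a graded $K$-module isomorphic to the space of $K$-finite
functions on $K/L$. In the Hermitian case $S(\p)^K$ is a polynomial algebra
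with generators of degrees $2,4,\ldots,2r$. Let $\mathcal J$ be the space of
${\rm ad}(U_q\kk)$-invariants in $U_-U_+$. With subscripts for the terms of the
filtrations, we obtain
$$\dim\mathcal J_{2n}=\frac{n^r}{(r!)^2}+O(n^{r-1}),\qquad
\dim\cH_{2n}\le d\cdot\dim\mathcal J_{2n}.\eqno(9.1)$$
The elements of $\mathcal J$ commute with $U_q\kk$. So they act by composition
on every $N^\tau$, and on $\cH$ they act as left multiplications.

\begin{lemma}\label{free}
If $u\in\mathcal J$ and $x\in\cH$ are non-zero, then $ux\ne0$.
\end{lemma}

{\bf Proof.} Filter $\gr U$ once more, by the total degree in all $E_i,F_i$. In
the resulting graded algebra all $E_i$ commute with all $F_j$. It is a skew
Laurent extension of the positive part of $U_q(\g\oplus\g)$, so it has no zero
divisors \cite{CK}. Hence $\gr U$ has none.

In $\gr U$ the elements $E_l$ and $F_lK_l$ commute up to a power of $q$. They
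are a lowest vector of $\p_+$ and a highest vector of $\p_-$. Their tensor
product, in either order, generates the tensor product of these
$U_q\kk$-modules. So $\p_+\p_-=\p_-\p_+$ in $\gr U$, and $U_-U_+$ is a
subalgebra of $\gr U$. The module $\gr U(\tau)$ is free over this subalgebra.
Thus a non-zero element of $U_-U_+$ kills no non-zero vector of $U(\tau)$.

\medskip
On the real span of $P$ introduce the $W$-invariant norm
$$|\mu|=\max_{w,w'\in W}\langle w\mu-w'\mu,\varpi_l^\vee\rangle.$$
Long roots have norm $2$. Let $\C[P]_n$ be the span of the $e^\mu$ with
$|\mu|\le n$.

The ring $\C[P]$ is free over $\cZ$ of rank $|W|$ \cite{St}. Choose a basis
$\{b_w\}$ and put
$$\widetilde\cH=\C[P]\otimes_\cZ\cH,\qquad
\widetilde\cH_n=\bigoplus_wb_w\otimes\cH_{2n}.$$

\begin{lemma}\label{degree}
For each $x\in\widetilde\cH$ there is $c$ such that
$\C[P]_n\,x\subset\widetilde\cH_{n+c}$ for all $n$.
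\end{lemma}

{\bf Proof.} Let $V$ be simple of highest weight $\mu$. The quantum trace of
$R_{21}R$ over $V$ is $Z_f$, where $f$ is the character of $V^*$ \cite{Dr1}.
The eigenvalues of $\varpi_l^\vee$ on $V$ differ by at most $|\mu|$. So the
matrix elements of $R$ and of $R_{21}$ have degree at most $|\mu|$. Every
$f\in\cZ\cap\C[P]_n$ is a combination of such characters with $|\mu|\le n$.
Hence $Z_f$ has degree at most $2n$.

Now write $f\in\C[P]_n$ as $\sum_wf_wb_w$ with $f_w\in\cZ$. Apply all elements
of $W$ to this equality and use Cramer's rule. It shows that the product of
$f_w$ with a fixed non-zero element of $\C[P]$ lies in $\C[P]_{n+c'}$. Newton
polytopes add under multiplication, so $f_w\in\C[P]_{n+c''}$. The constants do
not depend on $f$ or $n$, and the lemma follows.

\bigskip
\section{Principal series}

We use the following classical facts \cite{Kn,Mo,SpV}.

a) A Cayley transform identifies $\aaa^*$ with the real span of strongly
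orthogonal long roots $\gamma_1,\ldots,\gamma_r$. The non-zero projections of
roots to $\aaa^*$ are among $\pm\gamma_a$, $(\pm\gamma_a\pm\gamma_b)/2$ and
$\pm\gamma_a/2$. The little Weyl group $W_0$ consists of the $2^rr!$ signed
permutations of the $\gamma_a$. We embed it in $W$ so that it preserves a fixed
system of positive roots of $L$.

b) Let $\delta$ be an irreducible representation of $L$ and
$\nu\in\aaa^*_\C$. The $K$-module $I(\delta,\nu)$ does not depend on $\nu$, and
$\g$ acts on it polynomially in $\nu$. The infinitesimal character is
$\lambda_\delta+\nu$, where $\lambda_\delta$ is real, orthogonal to $\aaa^*$
and strictly dominant for $L$. One has $\lambda_{u\delta}=u\lambda_\delta$ for
$u\in W_0$.

c) For real $\nu$ outside countably many hyperplanes, $\lambda_\delta+\nu$ is
regular and $I(\delta,\nu)$ is simple. Two such modules are isomorphic only if
their parameters are conjugate under $W_0$.

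\medskip
Let $w$ run over representatives of $W/W_0$, and let $\delta$ run over the
constituents of $\tau|_L$. To each pair attach the affine subspace
$Y_{w,\delta}=w(\lambda_\delta+\aaa^*_\C)$ of $\h^*$. Different pairs may give
the same subspace $Y$. Each $Y$ is cut out by equations
$$(\mu,y)=c,\qquad\mu\in P,\quad c\in\mathbb R.\eqno(10.1)$$
Let $\mathcal O_Y$ be the ring of restrictions to $Y$ of the functions in
$\C[P]$.

\begin{lemma}\label{lattice}
$\mathcal O_Y$ is a ring of Laurent polynomials in $r$ variables, and $Y$ is
the universal cover of the corresponding complex torus. The image of $\C[P]_n$
in $\mathcal O_Y$ has dimension at least $2^rn^r/r!-O(n^{r-1})$.
\end{lemma}

{\bf Proof.} We may take $w=1$. Up to a constant factor, the restriction of
$e^\mu$ is determined by
$\pi(\mu)=(\langle\mu,\gamma_a^\vee\rangle)_a\in\Z^r$. Distinct values of $\pi$
give independent exponentials.

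The roots lying in $\aaa^*$ form a Levi subsystem. By a) it has type $A_1^r$ or
$C_r$, and in both cases the $\gamma_a^\vee$ are a basis of its coroot lattice.
So they are part of a basis of the coroot lattice of $\g$, and $\pi:P\to\Z^r$
is onto.

Let $k\in\Z^r$. The real weight $\sum k_a\gamma_a/2$ is mapped to $k$ and has
norm at most $\sum|k_a|$. Within a bounded distance of it there is $\mu\in P$
with $\pi(\mu)=k$. It remains to note that the inequality $\sum|k_a|\le n$ has
$2^rn^r/r!+O(n^{r-1})$ integer solutions.

\medskip
Put $H_\delta=\Hom_K(\tau,I(\delta,\nu))=\Hom_L(\tau,\delta)$, and
$$B_Y=\prod_{Y_{w,\delta}=Y}\End H_\delta,\qquad m(Y)=\dim B_Y.$$
Since $\sum_\delta(\dim H_\delta)^2=d$, we have
$$\sum_Ym(Y)=\frac{d\,|W|}{2^rr!}.\eqno(10.2)$$

For $y=w(\lambda_\delta+\nu)\in Y$, let $\cH$ act on
$H_\delta=Q(I(\delta,\nu))^\tau$, and let $f\in\C[P]$ act as $f(y)$. By Theorem
\ref{T1} ii) this defines a homomorphism $\ev_y:\widetilde\cH\to B_Y$. By Lemma
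\ref{stokes} iii) it is holomorphic in $y$. So we get a homomorphism $\ev_Y$
from $\widetilde\cH$ to the entire $B_Y$-valued functions on $Y$.

\begin{lemma}\label{onto}
For generic real $y\in Y$ the map $\ev_y$ is onto.
\end{lemma}

{\bf Proof.} Let $y=w(\lambda_\delta+\nu)=w'(\lambda_{\delta'}+\nu')$, and
suppose that $I(\delta,\nu)\simeq I(\delta',\nu')$. By c),
$(\delta',\nu')=(u\delta,u\nu)$ with $u\in W_0$. As $y$ is regular, $w'u=w$.
Hence $w'=w$, $u=1$ and $\delta'=\delta$.

So the factors of $B_Y$ correspond to pairwise non-isomorphic simple modules
with the real infinitesimal character $y$. By Section 7 their images under $Q$
are simple and pairwise non-isomorphic. The same then holds for the
$\cH$-modules $H_\delta$, and the density theorem applies.

\bigskip
\section{A count of dimensions}

\begin{proposition}\label{count}
The map $\ev=(\ev_Y)_Y$ is injective, and $\ev_Y(\widetilde\cH)$ has rank
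exactly $m(Y)$ over $\mathcal O_Y$.
\end{proposition}

{\bf Proof.} By Lemma \ref{onto} the rank is at least $m(Y)$. For each $Y$ take
any $m'(Y)\ge m(Y)$ elements $x_{Y,k}\in\widetilde\cH$ whose images under
$\ev_Y$ are independent over $\mathcal O_Y$.

If $Y'\ne Y$, one of the equations (10.1) of $Y'$ fails on $Y$. Then
$e^\mu-q^{2c}$ vanishes on $Y'$ but not on $Y$. After multiplying by such
functions we may assume that $\ev_{Y'}(x_{Y,k})=0$ for $Y'\ne Y$.

By Lemma \ref{degree}, the spaces $\C[P]_{n-c}\,x_{Y,k}$ lie in
$\widetilde\cH_n$ for a suitable $c$. So Lemma \ref{lattice} gives
$$\dim\ev(\widetilde\cH_n)\ge\sum_Ym'(Y)\,\frac{2^rn^r}{r!}-O(n^{r-1}).$$
On the other hand, (9.1) and (10.2) give
$$\dim\widetilde\cH_n\le\frac{d\,|W|\,n^r}{(r!)^2}+O(n^{r-1})
=\sum_Ym(Y)\,\frac{2^rn^r}{r!}+O(n^{r-1}).$$
It follows that $m'(Y)=m(Y)$ for all $Y$, and that
$\dim(\ker\ev\cap\widetilde\cH_n)=O(n^{r-1})$.

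The kernel is an ideal. If it contained $x\ne0$, it would contain
$\mathcal Jx$. By Lemma \ref{free} and (9.1) it would then grow at least like
$n^r$. So the kernel is zero.

\medskip
For $x\in\widetilde\cH$ let $t_Y(x)$ be the function whose value at $y\in Y$ is
the trace of left multiplication by $\ev_y(x)$ on $B_Y$. Choose $m(Y)$ elements
$x_{Y,k}$ whose images form a basis of $B_Y$ at generic $y$.

\begin{proposition}\label{trace}
The formula $t(x)=\bigl(t_Y(x\,x_{Y,k})\bigr)_{Y,k}$ defines an injective
$\cZ$-linear map
$$t:\cH\to\mathcal L=\bigoplus_Y\mathcal O_Y^{\,m(Y)}.$$
In particular, $\cH$ is a finitely generated $\cZ$-module.
\end{proposition}

{\bf Proof.} Let $x\in\widetilde\cH$. By Proposition \ref{count}, the matrix of
left multiplication by $\ev_Y(x)$ in the basis $\ev_Y(x_{Y,k})$ has entries in
the field of fractions of $\mathcal O_Y$. So $t_Y(x)$ is a rational function on
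the torus. It is entire on $Y$, hence has no poles, and so belongs to
$\mathcal O_Y$.

The trace form of the semisimple algebra $B_Y$ is non-degenerate. So $t(x)=0$
implies $\ev(x)=0$, and then $x=0$. Finally, $\mathcal L$ is finitely generated
over the Noetherian ring $\cZ$.

\bigskip
\section{From quantum modules to classical ones}

\begin{proposition}\label{jets}
Let $N$ be a quantum module killed by $\m_\lambda^k$, with
$\dim N^\tau<\infty$. Then $N^\tau$ is a subquotient of $Q(M)^\tau$ for some
$M$ which has a finite filtration by principal series modules. If $\lambda$ is
non-resonant, one can take $M\in HC_\lambda$.
\end{proposition}

{\bf Proof.} By the Artin--Rees lemma there is $k'$ such that
$t(x)\in\m_\lambda^{k'}\mathcal L$ implies $x\in\m_\lambda^k\cH$. The torus of
each $Y$ has finitely many points over $\m_\lambda$. Choose a lift $y\in Y$ of
each of them. For large $p$, an element of $\mathcal O_Y$ which vanishes to
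order $p$ at these lifts lies in $\m_\lambda^{k'}\mathcal O_Y$.

For each lift and each pair with $Y_{w,\delta}=Y$, write
$y=w(\lambda_\delta+\nu)$ and take the module of $p$-jets at $\nu$ of the
family $I(\delta,\cdot)$. Let $M$ be the direct sum of these modules. The
action of $U$ on $Q(M)$ is given by the jets of its action on the families
$Q(I(\delta,\cdot))$. Indeed, both actions are analytic in $h$ by Lemma
\ref{stokes} iii), and they have the same Taylor series.

Suppose $x\in\cH$ kills $Q(M)^\tau$. Then $\ev(x)$, and with it $t(x)$,
vanishes to order $p$ at all the lifts. So $x\in\m_\lambda^k\cH$, and $x$ kills
$N^\tau$. Thus $N^\tau$ is a module over the image of $\cH$ in
$\End Q(M)^\tau$. It is therefore a subquotient of a finite sum of copies of
$Q(M)^\tau$, and we replace $M$ by the corresponding sum.

Now let $\lambda$ be non-resonant. For a lift $y$ there is $u\in W$ with
$e^\mu(y)=e^\mu(u\lambda)$ for all $\mu\in P$. For each equation (10.1) of $Y$
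this gives $h((\mu,u\lambda)-c)\in2\pi i\Z$. By (2.1) we get
$(\mu,u\lambda)=c$. So $u\lambda$ lies in $Y$ and may be taken as the lift.
With this choice $M\in HC_\lambda$.

\medskip
{\bf Proof of Theorem \ref{T3}.} Let $N$ be finitely generated and killed by
$\m_\lambda^k$. For all sufficiently large $\tau$ it is a quotient of
$U(\tau)$. Then $N^\tau$ is a quotient of $\cH/\m_\lambda^k\cH$, which is
finite dimensional by Proposition \ref{trace}. So $N$ is admissible.

A simple quantum module $N$ has countable dimension, so the center acts on it
by scalars. Hence it is admissible. Choose $\tau$ with $N^\tau\ne0$. By
Proposition \ref{jets} the simple $\cH$-module $N^\tau$ is a subquotient of
some $Q(I(\delta,\nu))^\tau$. So $N$ is a subquotient of $Q(I(\delta,\nu))$.

\medskip
{\bf End of the proof of Theorem \ref{T2}.} By the same argument, a simple
object of $HC_{q,\lambda}$ is a subquotient of some $Q(M)$ with
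$M\in HC_\lambda$. By Proposition \ref{sub} it is the image of a simple object
of $HC_\lambda$. So there are finitely many simple objects, and we can choose
$\tau$ which has a $K$-type in common with each of them.

For any $N\in HC_{q,\lambda}$ the natural map
$$U(\tau)\otimes_\cH N^\tau\to N\eqno(12.1)$$
is then bijective. Indeed, its kernel and cokernel are killed by a power of
$\m_\lambda$ and have no $K$-type in common with $\tau$. So they have no simple
subquotients, and are zero.

By Propositions \ref{jets} and \ref{sub}, $N^\tau\simeq Q(M')^\tau$ for a
subquotient $M'$ of some $M\in HC_\lambda$. Applying (12.1) to $N$ and to
$Q(M')$, we get $N\simeq Q(M')$.

\bigskip
\section{Concluding notes}

At a non-resonant $\lambda$, Theorem \ref{T2} carries the classical theory over
to $U_q\g$. Simple modules are classified by the Langlands parameters for $G$.
The composition multiplicities of the quantized standard modules are those
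given by the Kazhdan--Lusztig--Vogan algorithm \cite{Vo}. The signatures of
invariant forms on each $K$-type are the classical ones.

Discrete series, their limits and the unitary modules
$A_{\mathfrak q}(\lambda)$ of \cite{KV} have real infinitesimal character. So
for every $q\in(0,1)$ the simple ones have simple unitarizable q-analogues,
with $K$-types given by Blattner's formula.

The generalized Verma modules $V_\pm(\mu)$, $\mu\in P$, on which \cite{SV} is
built, are the images under $Q$ of the classical ones. Indeed, by Proposition
\ref{sub} such an image is generated by its extreme vector, and it has the
right character.

The maximal ideals of $\cZ$ correspond to $W$-orbits of homomorphisms
$\chi:P\to\C^\times$. Such an ideal equals $\m_\lambda$ for some non-resonant
$\lambda$ exactly when the group of phases $\chi(\mu)/|\chi(\mu)|$, $\mu\in P$,
is torsion free. For the other central characters Theorem \ref{T3} places all
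simple modules in the principal series. We have not classified them, nor
decided which of them are unitarizable.

\bigskip
\section*{Appendix. Stokes matrices}

Let $D$ be a self-adjoint operator on a finite dimensional Hilbert space
$\mathcal V$. For an operator $A$ write $A=\sum_nA_n$ with $[D,A_n]=nA_n$. The
first two lemmas are of a standard kind (cf.\ \cite{BJL,Bo}). We include proofs
because we need the uniformity.

\begin{lemma}\label{scatter}
Suppose $\|A(x)\|\le c/x$ and $\|A'(x)\|\le c/x^2$ for $x\ge x_0>0$. Let
$\Psi$ and $\Psi_0$ be invertible solutions of $\Psi'=(iD+A(x))\Psi$ and
$\Psi_0'=(iD+A_0(x))\Psi_0$, with $\|\Psi_0^{\pm1}\|\le c$. Then
$\Gamma=\Psi_0^{-1}\Psi$ satisfies
$$\|\Gamma(\tilde x)\Gamma(x)^{-1}-1\|\le c'/x,\qquad
\tilde x\ge x\ge\max(x_0,c'),$$
where $c'$ depends only on $c$ and $D$.
\end{lemma}

{\bf Proof.} Put $B=i\sum_{n\ne0}A_n/n$. Then $B=O(1/x)$ and $[iD,B]=A_0-A$.
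The substitution $\Psi=(1+B)\Xi$ gives $\Xi'=(iD+A_0+O(x^{-2}))\Xi$. So
$(\Psi_0^{-1}\Xi)'=O(x^{-2})\,\Psi_0^{-1}\Xi$, and Gronwall's inequality
applies.

\medskip
Now let $A$ be a constant operator with $A_0$ skew-Hermitian, and consider
$$F'=(iD+A/z)F.\eqno({\rm A}.1)$$

\begin{lemma}\label{stokes}
i) There are unique solutions $F_+$ on $\C\setminus(-\infty,0]$ and $F_-$ on
$\C\setminus[0,\infty)$ such that $H_\pm(z)=F_\pm(z)e^{-izD}(\pm z)^{-A_0}$
tends to $1$ as $z\to\infty$ in the half-plane $\pm{\rm Re}\,z\ge0$.

ii) Define $C_\pm$ by $F_+=F_-C_+$ in the upper half-plane and $F_-=F_+C_-$ in
the lower one. Then $C_\pm=e^{\pi iA_0}+\sum_{\pm n>0}(C_\pm)_n$.

iii) Let $A=\kappa\Omega$, where $\Omega$ depends holomorphically on parameters
and $\Omega_0$ is a fixed self-adjoint operator. Then the limits along the real
axis which define $F_\pm$ and $C_\pm$ converge locally uniformly in the
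parameters and in $\kappa$ near the imaginary axis. In particular, $F_\pm$ and
$C_\pm$ are holomorphic in all these variables.
\end{lemma}

{\bf Proof.} Take any invertible solution $\Psi$ and $\Psi_0=e^{ixD}x^{A_0}$.
By Lemma \ref{scatter}, $\Gamma$ has an invertible limit at $+\infty$. Put
$F_+=\Psi\,\Gamma(\infty)^{-1}$. Then $H_+\to1$ along the positive axis, and
this property determines $F_+$. Solving (A.1) along vertical segments of fixed
length shows that $H_+\to1$ along every horizontal ray directed to the right.

Let ${\rm Re}\,z\ge0$. Apply Lemma \ref{scatter} on the ray $z+s$, $s\ge0$,
with
$$x=|z|+s,\qquad\Psi_0=e^{isD}(z+s)^{A_0}z^{-A_0},\qquad
\Psi=H_+(z+s)\Psi_0.$$
The constant $c$ can be chosen independently of $z$. Since $\Gamma$ starts at
$H_+(z)$ and tends to $1$, we get $H_+(z)=1+O(1/|z|)$. The solution $F_-$ is
treated in the same way.

For $z=it$, $t\to+\infty$, the operator
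$$H_-^{-1}H_+=\sum_ne^{-nt}\,z^{A_0}e^{-\pi iA_0}(C_+)_n\,z^{-A_0}$$
tends to $1$, while $z^{\pm A_0}$ stay bounded. This gives ii) for $C_+$. For
$C_-$ use $z=-it$.

For $\kappa$ near the imaginary axis one has
$\|x^{\pm A_0}\|\le x^{\varepsilon}$ for $x\ge1$, with $\varepsilon<1/2$. The
proof of Lemma \ref{scatter} then goes through with the bound
$c'x^{2\varepsilon-1}$, locally uniformly in all variables. This gives iii).

\begin{lemma}\label{liouville}
Suppose that no sum of real parts of eigenvalues of $A$ is a negative integer.
Then a subspace $\mathcal V'\subset\mathcal V$ stable under $D$, $A_0$, $C_+$
and $C_-$ is stable under $A$.
\end{lemma}

{\bf Proof.} Let $p=\dim\mathcal V'>0$, and let $\omega$ span
$\bigwedge^p\mathcal V'$. Let $a$ and $b$ be the traces of $A_0$ and $D$ on
$\mathcal V'$, so that $a$ is imaginary. Consider the functions
$$\varphi_\pm(z)=\bigl(\textstyle\bigwedge^pH_\pm(z)\bigr)\omega
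=(\pm z)^{-a}e^{-ibz}\bigl(\textstyle\bigwedge^pF_\pm(z)\bigr)\omega.$$
By Lemma \ref{stokes} ii), both $C_+$ and $C_-$ have determinant $e^{\pi ia}$
on $\mathcal V'$. Hence $\varphi_+=\varphi_-$ in the upper and in the lower
half-plane. We obtain a holomorphic function $\varphi$ on $\C\setminus\{0\}$
which tends to $\omega$ at infinity.

The point $0$ is a regular singular point of (A.1), so $\varphi$ is meromorphic
there. The function $z^ae^{ibz}\varphi(z)$ solves the $p$-th exterior power of
(A.1). If $\varphi$ had a pole of order $k>0$, its leading coefficient would
show that $a-k$ is a sum of $p$ eigenvalues of $A$. This is excluded. So
$\varphi\equiv\omega$ by Liouville's theorem.

Thus $F_+(z)\mathcal V'=\mathcal V'$ for all $z$. Differentiating, we find that
$iD+A/z$ preserves $\mathcal V'$, and hence so does $A$.

\bigskip
\end{document}
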